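\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{geometry}

\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dps}{\displaystyle}

\begin{document}

\title{Stable numerical boundary conditions of arbitrary order\\
for hyperbolic problems on curved domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
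\maketitle

\begin{abstract}
The theory of Gustafsson, Kreiss and Sundstr\"om decides whether a given numerical boundary condition is stable.
It does not say whether a stable and accurate one exists. We prove an existence theorem that holds on curved
domains, in any dimension and at any order. We consider a symmetric hyperbolic system with noncharacteristic,
strictly dissipative boundary conditions, and {\it any} explicit Cartesian scheme that is contractive in $\ell^2$
in the absence of boundary. We construct explicit local ghost values, of any prescribed order, for which the scheme
satisfies both the strong stability estimate and the semigroup estimate. The time step and the growth rate are
those of the Cauchy problem, however the boundary cuts the grid, and the order of convergence is that of the
interior scheme. A local change of unknown extends the result to dissipative schemes with arbitrarily many time
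levels that have a smooth symmetrizer. We also show that the theorem fails for characteristic boundaries.
\end{abstract}
\bigskip

The following notation is used throughout. The torus $\R^d/\Z^d$ is denoted $\T^d$. The (conjugate) transpose of a
vector or matrix $v$ is $v^*$, and $|\cdot|$ is the Euclidean norm or the induced matrix norm. For grid functions,
$\langle \cdot,\cdot \rangle$ and $|\cdot|_2$ are the {\it unweighted} $\ell^2$ scalar product and norm. A function
defined on part of the grid is extended by zero. The letters $c,C$ stand for positive constants that do not depend
on the mesh size $h$, which is always assumed to be small enough.

\section{Introduction}
\label{intro}

Let $\Omega$ be an open subset of $\T^d$ with a nonempty smooth boundary and outward unit normal $\nu$. Up to a
dilation, this includes all smooth bounded domains of $\R^d$, as well as periodic channels. We wish to approximate
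the solution $u$, with values in $\R^N$, of
\begin{equation}
\label{ibvp}
\begin{cases}
L\, u := \partial_t u +{\dps \sum_{i=1}^d} A_i(x)\, \partial_i u +D(x)\, u =0 \, ,& t>0\, ,\quad x \in \Omega \, ,\\
B(y)\, u(t,y) =g(t,y) \, ,& t>0\, ,\quad y \in \partial \Omega \, ,\\
u(0,x) =u_0(x) \, ,& x \in \Omega \, .
\end{cases}
\end{equation}
The real matrices $A_i,D$ are smooth on $\T^d$. Since only the kernel of $B(y)$ matters, we take for $B$ a smooth
field of orthogonal projectors. The theory of \eqref{ibvp} can be found in \cite{BS}.

The discretization uses the Cartesian grid $\G:=h\, \Z^d/\Z^d$, where $1/h$ is an integer. This grid is not fitted
to the boundary. The time step is $\Delta t=\lambda \, h$ with $\lambda>0$ fixed, and $t_n:=n\, \Delta t$. We are
given an interior scheme
\begin{equation}
\label{defQ}
(Q\, U)(x) :=\sum_{\ell \in \Z^d,\ |\ell| \le r} C_\ell(x,h)\, U(x+h\, \ell) \, ,
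\end{equation}
whose real $N' \times N'$ coefficients are smooth on $\T^d \times [0,1]$. The basic case is $N'=N$. Allowing $N'>N$
lets us write a scheme with several time levels as a one-step scheme. Adding zero coefficients if necessary, we
assume $r \ge \sqrt d$. The {\it interior points} and the {\it ghost points} are
\begin{equation*}
\Omega_h :=\G \cap \Omega \, ,\qquad
\Gamma_h :=\{ x \in \G \setminus \Omega \, ,\ \text{\rm dist}(x,\Omega) \le r\, h \} \, .
\end{equation*}
To apply $Q$ on $\Omega_h$ one needs values on $\Gamma_h$. The complete scheme is therefore
\begin{equation}
\label{scheme}
\begin{cases}
U^{n+1} =Q\, U^n +\Delta t\, F^n & \text{on } \Omega_h \, ,\quad n \ge s \, ,\\
U^n ={\dps \sum_{\sigma=0}^s} \cB_\sigma \, U^{n-\sigma} +G^n & \text{on } \Gamma_h \, ,\quad n \ge s+1 \, ,\\
U^n =f^n & \text{on } \Omega_h \cup \Gamma_h \, ,\quad n=0,\dots,s \, .
\end{cases}
\end{equation}
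To approximate \eqref{ibvp} one takes $F^n=0$ and $G^n=\sum_{\sigma=0}^s \cE_\sigma \, g(t_{n-\sigma})$. The
operators $\cB_\sigma,\cE_\sigma$ are the numerical boundary conditions. We want them to be explicit and local.

\begin{definition}[Closure]
\label{defclosure}
A closure is a family of operators $\cB_0,\dots,\cB_s,\cE_0,\dots,\cE_s$, indexed by $h$, with the following
property for some $s$ and $\rho$ independent of $h$. For all $x \in \Gamma_h$, the vector $(\cB_\sigma U)(x)$,
resp. $(\cE_\sigma g)(x)$, is a linear combination of at most $\rho$ values of $U$ at points of $\Omega_h$, resp.
of $g$ at points of $\partial \Omega$. These points lie within distance $\rho \, h$ of $x$, and the matrix
coefficients have norm at most $\rho$.
\end{definition}

Stability is measured in the norms
\begin{equation*}
\| U \|^2 :=h^d \sum_{x \in \Omega_h \cup \Gamma_h} |U(x)|^2 \, ,\qquad
|U|_\Gamma^2 :=h^{d-1} \sum_{x \in \Gamma_h} |U(x)|^2 \, .
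\end{equation*}

\begin{definition}[Strong stability with nonzero initial data]
\label{defstab}
The scheme \eqref{scheme} is strongly stable with rate $\omega \ge 0$ if there is a constant $C$ such that for all
small $h$, all $\gamma>\omega$, all $n_*>s$ and all data $f,F,G$,
\begin{multline}
\label{stab}
\max_{0 \le n \le n_*} {\rm e}^{-2\gamma t_n} \, \| U^n \|^2
+\sum_{n=0}^{n_*} \Delta t \, {\rm e}^{-2\gamma t_n} \, \big( \gamma_* \, \| U^n \|^2 +|U^n|_\Gamma^2 \big) \\
\le C \, \left\{ \sum_{n=0}^s \| f^n \|^2 +\sum_{n=s+1}^{n_*} \Delta t \, {\rm e}^{-2\gamma t_n} \,
\Big( \dfrac{1}{\gamma_*} \, \| F^{n-1} \|^2 +|G^n|_\Gamma^2 \Big) \right\} \, ,
\end{multline}
where $\gamma_*:=(\gamma-\omega)/(1+(\gamma-\omega)\, \Delta t)$.
\end{definition}

For $f=0$, \eqref{stab} contains the estimate of \cite{GKS}, with the trace measured on the ghost points. For
$F=G=0$ it contains the semigroup estimate $\| U^n \|^2 \le C\, {\rm e}^{2\omega t_n} \sum_{\sigma \le s} \| f^\sigma
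\|^2$. When $\omega=0$, the solution is thus bounded for all time, uniformly in $h$.

The classical theory of such estimates is a tool for checking a given closure. On a half-line \cite{GKS}, and on a
half-space for dissipative schemes \cite{Mi}, stability with zero initial data is characterized by a condition on
normal modes. Nonzero initial data were incorporated in \cite{Wu,CG} for schemes with two time levels. Schemes with
more levels were treated by Coulombel in \cite{C1}, which is the starting point of the present work, and then in
\cite{C2}. The results of \cite{Wu,CG,C1,C2} take a strongly stable closure as a hypothesis, and they require the
boundary to be a grid plane. This leaves a more basic question open.
\begin{quote}
Given a stable scheme of high order and a smooth domain, is there a closure that preserves its stability, its time
step and its order?
\end{quote}

Answers are known in particular situations. In one dimension, Goldberg and Tadmor \cite{GT} give stability criteria
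for translatory closures that are independent of the interior scheme. Summation by parts \cite{KS,St} closes centered
differences on grids that are fitted to the boundary. When the boundary cuts the grid, some cells are arbitrarily
small and their arrangement is irregular. Special schemes of low order have been designed for this case, see for
instance \cite{AD,KPY,BHL,EMNS}, and \cite{SBL} contains high order constructions for specific stencils. The inverse
Lax--Wendroff procedure \cite{TS} reaches any order formally. Its stability has been examined in one dimension, scheme
by scheme, and depends on the position of the boundary \cite{VS,BLS}. We know of no earlier result that provides, for
an arbitrary interior scheme of high order, a closure of the same order with a proof of stability on a curved domain.

Theorem \ref{thm1} below answers the question positively for noncharacteristic, strictly dissipative problems and
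for all schemes that are contractive in $\ell^2$. This is the stability hypothesis under which semigroup estimates
are obtained in \cite{CG} and in \cite[Corollary 1]{C1}. Corollary \ref{coro2} deals with more time levels. These are
existence results: the closure is given by explicit formulas, but its stencil may be wide and we do not try to
optimize it. We do not treat reflecting boundary conditions, nor conditions that merely satisfy the uniform
Kreiss--Lopatinskii condition.

\section{Assumptions and main result}
\label{section2}

For $y \in \partial \Omega$, let $A_\nu(y):=\sum_i \nu_i(y)\, A_i(y)$. The first two assumptions concern the
continuous problem.

\begin{assumption}[Noncharacteristic boundary]
\label{ass1}
The matrix $A_\nu(y)$ is invertible for all $y \in \partial \Omega$.
\end{assumption}

\begin{assumption}[Strict dissipativity]
\label{ass2}
The matrices $A_i$ are symmetric, and there is $\alpha>0$ such that $w^* A_\nu(y)\, w \ge \alpha \, |w|^2$ for all
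$y \in \partial \Omega$ and $w \in \ker B(y)$.
\end{assumption}

Both hold for every symmetric system with maximal strictly dissipative boundary conditions. Examples are the Dirac
system on a bounded domain with absorbing conditions, and the linearized Euler equations between a subsonic inflow
boundary and a subsonic outflow boundary with the incoming characteristic variables prescribed.

We next specify what $U^n$ approximates. The {\it samples} of a function $v(t,x)$ are
\begin{equation*}
(\cJ v)^n(x) :=\sum_{|\sigma| \le r,\ |\ell| \le r} J_{\sigma,\ell} \, v(t_{n+\sigma},x+h\, \ell) \, ,\qquad
E:=\sum_{\sigma,\ell} J_{\sigma,\ell} \, ,
\end{equation*}
where the $J_{\sigma,\ell}$ are fixed real $N' \times N$ matrices. In the basic case, $(\cJ v)^n=v(t_n)$ and $E=I$.
For a scheme with $k+2$ time levels, $(\cJ v)^n=(v(t_{n+k}),\dots,v(t_n))$.

\begin{assumption}[Consistent and contractive scheme]
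\label{ass3}
One has $E^*E=I$ and, for all $x \in \T^d$,
\begin{equation}
\label{consistency}
\sum_\ell C_\ell(x,0)\, E=E \, ,\qquad E^* \sum_\ell \ell_i \, C_\ell(x,0)\, E =-\lambda \, A_i(x) \, ,\quad
i=1,\dots,d \, .
\end{equation}
Moreover there is $\omega \ge 0$ such that $|Q\, U|_2 \le {\rm e}^{\omega \Delta t}\, |U|_2$ for all $h$ and all
functions $U$ on the whole grid $\G$.
\end{assumption}

No dissipation is required, and glancing waves are allowed. For constant coefficients and $D=0$, Assumption
\ref{ass3} holds with $\omega=0$ for schemes of arbitrarily high order. For example, take centered differences of
order $4\, k$ in space and the Taylor method of order $4\, k$ in time, under the usual CFL condition. The symbol of
$Q$ is then a normal matrix with spectrum in the closed unit disk.

Given a closure, we let
\begin{equation}
\label{defLambda}
\Lambda^n[v] :=\sum_{\sigma=0}^s \Big( \cB_\sigma \, (\cJ v)^{n-\sigma} +\cE_\sigma \, \big( B\, v(t_{n-\sigma})
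\big) \Big) \, ,\qquad n \in \Z \, ,
\end{equation}
be the ghost values that it computes from the samples and the boundary data of $v$.

\begin{definition}[Accuracy]
\label{deforder}
Norms of $v$ are taken on $\R \times \T^d$.
\begin{itemize}
\item The scheme $Q$ has order $p$ if $|(\cJ v)^{n+1}-Q\, (\cJ v)^n|(x) \le C\, h^{p+1}\, \| v \|_{C^{p+1}}$ whenever
$L\, v$ and its derivatives up to order $p-1$ vanish at $(t_n,x)$.
\item A closure has order $q$ if $|\Lambda^n[v]-(\cJ v)^n| \le C\, h^q \, \| v \|_{C^q}$ on $\Gamma_h$ whenever
$L\, v$ and its derivatives up to order $q-2$ vanish on $\{ t_n \} \times \partial \Omega$.
\item A closure is exact on constants if $\Lambda^n[w]=E\, w$ for all constant vectors $w \in \R^N$.
\end{itemize}
\end{definition}

\begin{theorem}
\label{thm1}
Let Assumptions \ref{ass1}, \ref{ass2} and \ref{ass3} be satisfied. For every integer $q \ge 1$, there exists a
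closure of order $q$ for which the scheme \eqref{scheme} is strongly stable with rate $\omega$.
\end{theorem}

The interior scheme is applied unchanged at every grid point of $\Omega$, however close to the boundary. The ratio
$\lambda$ and the rate $\omega$ are those of Assumption \ref{ass3}. In particular there is no small cell restriction,
and the boundary causes no additional exponential growth. Assumption \ref{ass1} cannot simply be dropped: Appendix
\ref{appA} gives a characteristic problem for which no closure of order $2$ satisfies even the semigroup estimate.

As in the one-dimensional theory of Gustafsson \cite{Gu}, the local error at the boundary may be one order larger
than the local error in the interior.

\begin{corollary}
\label{coro1}
Under the assumptions of Theorem \ref{thm1}, let $Q$ have order $p \ge 1$, and use the closure of order $q=p$. Let
$u \in C^{p+1}(\R \times \T^d)$ satisfy \eqref{ibvp} for $0 \le t \le T$. If $\| f^n-(\cJ u)^n \| =O(h^p)$ for
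$n=0,\dots,s$, then
\begin{equation*}
\max_{0 \le t_n \le T} \| U^n-(\cJ u)^n \| +\Big( \sum_{0 \le t_n \le T} \Delta t \, |U^n-(\cJ u)^n|_\Gamma^2
\Big)^{1/2} =O(h^p) \, .
\end{equation*}
\end{corollary}

Here $u$ is any extension of the solution outside $[0,T] \times \overline{\Omega}$. Since $s$ does not depend on $h$,
the starting values can be obtained from $u_0$ by a Taylor expansion in time.

Schemes with several time levels are usually not contractive. For constant coefficients $C_\ell$, let ${\mathcal A}
(\xi):=\sum_\ell C_\ell \, {\rm e}^{i\, \ell \cdot \xi}$ be the amplification matrix. We say that $Q$ has a {\it smooth
dissipative symmetrizer} if there are an integer $m \ge 1$ and a smooth, $2\pi$-periodic, positive definite Hermitian
matrix $H(\xi)$ such that
\begin{equation}
\label{symmetrizer}
{\mathcal A}(\xi)^* H(\xi)\, {\mathcal A}(\xi) \le \big( 1-c\, |\xi|^{2m} \big) \, H(\xi) \quad
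\text{on } [-\pi,\pi]^d \, ,\qquad E^* H(0)\, E=I \, .
\end{equation}
Inequalities of this kind go back to Kreiss \cite{K}.

\begin{corollary}
\label{coro2}
Let Assumptions \ref{ass1} and \ref{ass2} be satisfied, with constant $A_i$ and $D=0$. Let $Q$ be a scheme of order
$p \ge 1$ with constant coefficients and a smooth dissipative symmetrizer. Then there is a finite difference operator
$S$, whose inverse is also a finite difference operator, such that $S\, Q\, S^{-1}$, with the samples $S\, \cJ$, has
order $p$ and satisfies Assumption \ref{ass3} with $\omega=0$.

Theorem \ref{thm1} and Corollary \ref{coro1} therefore apply to the unknown $\widetilde U=S\, U$. The resulting method
is strongly stable with rate $0$ and converges with order $p$. The function $U=S^{-1}\, \widetilde U$ satisfies the
original recurrence $U^{n+1}=Q\, U^n$ at all interior points outside a layer of width $O(h)$ along $\partial \Omega$.
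\end{corollary}

\begin{remark}
The inequality in \eqref{symmetrizer} is linear in $H$, so $H$ can be built with a partition of unity. Assume that the
spectral radius of ${\mathcal A}(\xi)$ is at most $1-c\, |\xi|^{2m}$. Then only the neighborhood of $\xi=0$ needs
attention. Assume also that the $N'-N$ parasitic eigenvalues of ${\mathcal A}(0)$ lie in the open unit disk. Near $0$,
${\mathcal A}$ then splits smoothly into a strictly stable block and a principal block of size $N$, written in a basis
that equals $E$ at $\xi=0$. If the principal block is normal, \eqref{symmetrizer} holds. This covers all such schemes
for scalar equations. It also covers those obtained by applying an explicit linear multistep method to a space
discretization whose symbol is normal.
\end{remark}

The proof of Theorem \ref{thm1} separates stability from accuracy. We first build a closure that is only exact on
constants. Its ghost values are constant on large patches of the boundary, and are chosen so that the flux which the
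scheme sends out of $\Omega$ is balanced on each patch. We then show that any order of accuracy can be reached by a
correction of {\it arbitrarily small norm}, which strong stability absorbs.

Several ingredients are borrowed. Extending the discrete solution outside $\Omega$ in order to use the contractivity
of $Q$ comes from \cite{Wu,CG,C1}, where the extension is by zero. The patches resemble the merged cells of cut cell
methods. Trading normal derivatives for tangential and time derivatives is the principle of the inverse Lax--Wendroff
procedure \cite{GT,TS}, and least squares fits of local polynomials are used for boundary treatments in
\cite{DDJ,LMN}. The main new points are the flux inequality of Lemma \ref{lemflux} and the bound \eqref{smallK}.

\section{Proof of Theorem \ref{thm1}}
\label{section3}

\subsection{Reduction to a closure that is exact on constants}

Theorem \ref{thm1} is the combination of the next two results.

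\begin{proposition}
\label{prop1}
Let Assumptions \ref{ass2} and \ref{ass3} be satisfied. There exists a closure with $s=0$ that is exact on constants,
and for which \eqref{scheme} is strongly stable with rate $\omega$.
\end{proposition}

\begin{proposition}
\label{prop2}
Let Assumption \ref{ass1} be satisfied, and let $E$ be injective. Assume that \eqref{scheme} is strongly stable with
rate $\omega$ for some closure that is exact on constants. Then for every $q \ge 1$, it is strongly stable with rate
$\omega$ for some closure of order $q$.
\end{proposition}

Proposition \ref{prop2} uses neither symmetry, nor dissipativity, nor any property of $Q$. It can be applied whenever
a stable closure of low order is known, by whatever method.

\subsection{Grid points near the boundary}
\label{counting}

Let $\delta(x):=\text{\rm dist}(x,\Omega)/h$. If $y \in \partial \Omega$, $|x-y| \le R\, h$ and $R\, h$ is small, then
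\begin{equation}
\label{flat}
\delta(x) =\max \big( 0,\nu(y) \cdot (x-y)/h \big) +O(R^2\, h) \, .
\end{equation}
A rectangular box of any orientation, whose sides $a_1\, h,\dots,a_d\, h$ satisfy $a_i \ge 2\sqrt d$, contains between
$c\, a_1 \cdots a_d$ and $C\, a_1 \cdots a_d$ grid points. Hence, if $1 \le \beta \le R$ and $R^2\, h \le 4$,
\begin{equation}
\label{count}
\# \{ x \in \G \setminus \Omega \, ,\ |x-y| \le R\, h \, ,\ \delta(x) \le \beta \} \le C\, \beta \, R^{d-1} \, .
\end{equation}
Moreover, {\it every point of $\partial \Omega$ lies within $r\, h$ of a ghost point}. Indeed the closed exterior
tangent ball of diameter $\sqrt d \, h$ contains a grid point.

We now divide the boundary into patches. Let $K$ be large, and let
\begin{equation*}
\kappa :=\sqrt K \ge 2\, r \, ,\qquad h \le K^{-3} \, .
\end{equation*}
Until $K$ is fixed, constants do not depend on it. Let $\cY$ be a maximal subset of $\partial \Omega$ whose points are
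at mutual distance at least $K\, h$. For $x \in \G$, let $y(x)$ be the point of $\cY$ nearest to $x$, ties being broken
arbitrarily. For $y \in \cY$, set
\begin{equation*}
Z_y :=\{ x \in \G \setminus \Omega \, ,\ y(x)=y \, ,\ \delta(x) \le 2\, \kappa \} \, ,\qquad
\Gamma_y :=Z_y \cap \Gamma_h \, .
\end{equation*}
The sets $\Gamma_y$ form a partition of $\Gamma_h$. A point $x \in Z_y$ is called {\it regular} if $y(x+h\, \ell)=y$
for all $|\ell| \le r$. Otherwise it is an {\it edge point}.

\begin{lemma}
\label{lemcount}
For $K$ large enough and all $y \in \cY$:
\begin{itemize}
\item[(i)] for $1 \le \beta \le 2\, \kappa$, at most $C\, \beta \, K^{d-1}$ points of $Z_y$ satisfy $\delta \le \beta$;
\item[(ii)] at least $c\, \kappa \, K^{d-1}$ points of $Z_y$ satisfy $5\, \kappa/4 \le \delta \le 7\, \kappa/4$;
\item[(iii)] $Z_y$ contains at most $C\, \kappa^{-1} K^{d-1}$ edge points.
\end{itemize}
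\end{lemma}

\begin{proof}
By maximality, each boundary point is within $K\, h$ of $\cY$. Hence $Z_y$ lies in the ball of center $y$ and radius
$2\, K\, h$, and (i) follows from \eqref{count}.

All grid points with $|x-y|<K\, h/2$ satisfy $y(x)=y$. By \eqref{flat}, this ball contains a box with one side of order
$\kappa \, h$ and $d-1$ sides of order $K\, h$ on which $5\, \kappa/4 \le \delta \le 7\, \kappa/4$. This gives (ii).

Let $x \in Z_y$ be an edge point, with $y'=y(x+h\, \ell) \neq y$. Then $|y'-y| \le 5\, K\, h$, which leaves at most $C$
choices for $y'$ (and none if $d=1$). The point $x$ lies within $r\, h$ of the bisecting hyperplane of $y$ and $y'$.
The unit normal $e$ of this hyperplane is the direction of a short chord of $\partial \Omega$, so $|e \cdot \nu(y)| \le
C\, K\, h$. By \eqref{flat}, $x$ lies in a box that depends only on $y,y'$, with one side $C\, h$, one side $C\, \kappa
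\, h$ and $d-2$ sides $C\, K\, h$. This box contains at most $C\, \kappa \, K^{d-2}=C\, \kappa^{-1} K^{d-1}$ grid
points.
\end{proof}

\subsection{Proof of Proposition \ref{prop1}}

\subsubsection{A flux inequality}

Let $P$ denote multiplication by the indicator function of $\Omega_h$. Outside $\Omega$, the function $Q\, P\, U$ is
what one step of the scheme sends out of the domain. It is supported in $\Gamma_h$. For a constant state, its sum over
a patch is described by the $N \times N$ matrix
\begin{equation*}
M_y :=\sum_{x \in \Gamma_y} M(x) \, ,\qquad M(x):=E^* \sum_{\ell \, :\, x+h\ell \in \Omega} C_\ell(x,h)\, E \, .
\end{equation*}
Lemma \ref{lemcount} gives $|M_y| \le C\, K^{d-1}$. The matrix $M_y$ depends on the details of the way the boundary
cuts the grid, and we shall never need to compute it.

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $]-\infty,1]$ and to $0$ on $[2,+\infty[$, with $\chi \,
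\chi'<0$ on $[5/4,7/4]$. To a family $w=(w_y)_{y \in \cY}$ with $w_y \in \ker B(y)$, we associate
\begin{equation}
\label{defW}
W(x) :=\begin{cases}
\chi \big( \delta(x)/\kappa \big) \, E\, w_{y(x)} & \text{if } x \in \G \setminus \Omega \, ,\\
0 & \text{if } x \in \Omega_h \, ,
\end{cases}
\qquad [w]^2 :=K^{d-1} \sum_{y \in \cY} |w_y|^2 \, .
\end{equation}
By Lemma \ref{lemcount} (i),
\begin{equation}
\label{sizeW}
|W|_2^2 \le C\, \kappa \, [w]^2 \, ,\qquad \sum_{\delta(x) \le 2r} |W(x)|^2 \le C\, [w]^2 \, .
\end{equation}

\begin{lemma}
\label{lemflux}
There is $c_0>0$ such that, for $K$ large enough and all such families $w$,
\begin{equation}
\label{flux}
\langle W,W-Q\, W \rangle \le \sum_{y \in \cY} w_y^* M_y \, w_y -c_0 \, [w]^2 \, .
\end{equation}
\end{lemma}

\begin{proof}
We sum the quantity $j(x):=W(x)^* (W-Q\, W)(x)$ over the sets $Z_y$, and distinguish three kinds of points.

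If $x \in Z_y$ is an edge point, $|j(x)|$ and $|w_y^* M(x)\, w_y|$ are bounded by $C \sum_{|y'-y| \le 5Kh}
|w_{y'}|^2$. By Lemma \ref{lemcount} (iii), the edge points contribute $O(\kappa^{-1})\, [w]^2$ to each side of
\eqref{flux}.

If $x \in \Gamma_y$ is regular, then $W(x+h\, \ell)$ equals $E\, w_y$ when $x+h\, \ell \notin \Omega$, because $2\, r
\le \kappa$. It equals $0$ otherwise. The first relation in \eqref{consistency} gives
\begin{equation*}
j(x) =w_y^* M(x)\, w_y +O(h)\, |w_y|^2 \, .
\end{equation*}
These points contribute $\sum_y w_y^* M_y \, w_y +O(\kappa^{-1})\, [w]^2$.

If $x \in Z_y \setminus \Gamma_h$ is regular, its whole stencil lies outside $\Omega$. On this stencil, $W=\psi \, E\,
w_y$ with $\psi:=\chi(\delta/\kappa)$. The function $\psi$ is smooth, and near $x$ it satisfies
\begin{equation*}
h\, \nabla \psi =\kappa^{-1} \chi'(\delta/\kappa) \, \big( \nu(y)+O(K\, h) \big) \, ,\qquad
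h^2 \, \nabla^2 \psi =O(\kappa^{-2}) \, .
\end{equation*}
Since $K\, h \le \kappa^{-2}$, a Taylor expansion and \eqref{consistency} give
\begin{equation*}
j(x) =\dfrac{\lambda}{\kappa} \, (\chi \, \chi')\big( \delta(x)/\kappa \big) \, w_y^* A_\nu(y)\, w_y
+O(\kappa^{-2})\, |w_y|^2 \, .
\end{equation*}
By Lemma \ref{lemcount} (i), the remainders sum to $O(\kappa^{-1})\, [w]^2$. By Assumption \ref{ass2}, the main term
is nonpositive at every point. By Lemma \ref{lemcount} (ii) and (iii), it is at most $-c\, \kappa^{-1} |w_y|^2$ at no
fewer than $c\, \kappa \, K^{d-1}$ regular points of $Z_y \setminus \Gamma_h$.

Altogether, $\langle W,W-Q\, W \rangle \le \sum_y w_y^* M_y \, w_y -(c-C\, \kappa^{-1})\, [w]^2$, which proves
\eqref{flux} for large $K$.
\end{proof}

\subsubsection{The closure and its energy balance}

We now fix $K$. Assumption \ref{ass3} and \eqref{sizeW} give
\begin{equation*}
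\langle W,W-Q\, W \rangle \ge (1-{\rm e}^{\omega \Delta t})\, |W|_2^2 \ge -C\, h\, [w]^2 \, .
\end{equation*}
Apply \eqref{flux} to a family with only one nonzero term. For small $h$, we get
\begin{equation}
\label{coercive}
w^* M_y \, w \ge \dfrac{c_0}{2} \, K^{d-1}\, |w|^2 \qquad \text{for all } y \in \cY \, ,\ w \in \ker B(y) \, .
\end{equation}
Given $U$ on $\Omega_h$ and $g$ on $\partial \Omega$, define $\phi_y \in \R^N$ by the $N$ equations
\begin{equation}
\label{closure0}
B(y)\, \phi_y =B(y)\, g(y) \, ,\qquad
\big( I-B(y) \big) \, \Big( M_y \, \phi_y -\sum_{x \in \Gamma_y} E^* (Q\, P\, U)(x) \Big) =0 \, .
\end{equation}
By \eqref{coercive}, this system has a unique solution, whose coefficients are bounded uniformly in $h$. We set
\begin{equation*}
(\cB_0 \, U+\cE_0 \, g)(x) :=E\, \phi_y \qquad \text{for } x \in \Gamma_y \, .
\end{equation*}
This is a closure with $s=0$. It is exact on constants: if $U=E\, w$ and $g=B\, w$ for a constant $w$, then $\phi_y=w$
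solves \eqref{closure0}.

\begin{lemma}
\label{lemenergy}
Let $U$ be defined on $\Omega_h \cup \Gamma_h$ and satisfy $U=\cB_0 \, U+G$ on $\Gamma_h$. Then
\begin{equation}
\label{energy}
\| P\, Q\, U \|^2 +c\, \Delta t \, |U|_\Gamma^2 \le {\rm e}^{2\omega \Delta t}\, \| P\, U \|^2
+C\, \Delta t \, |G|_\Gamma^2 \, .
\end{equation}
\end{lemma}

\begin{proof}
Let $w_y \in \ker B(y)$ be the solution of \eqref{closure0} for $g=0$, and let $W$ be given by \eqref{defW}. The
function
\begin{equation*}
V :=P\, U+W+G
\end{equation*}
is defined on the whole grid and coincides with $U$ on $\Omega_h \cup \Gamma_h$. Hence $P\, Q\, U=P\, Q\, V$. Since $W$
vanishes on $\Omega_h$, we have $|(I-P)\, Q\, V|_2^2 \ge 2\, \langle W,Q\, V \rangle -|W|_2^2$. Assumption \ref{ass3}
therefore gives
\begin{equation*}
|P\, Q\, U|_2^2 \le {\rm e}^{2\omega \Delta t}\, \big( |P\, U|_2^2+|W+G|_2^2 \big) -2\, \langle W,Q\, V \rangle
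+|W|_2^2 \, .
\end{equation*}
The functions $G$ and $Q\, G$ are supported in $\{ \delta \le 2\, r \}$. Expanding and using \eqref{sizeW}, we obtain
\begin{multline*}
|P\, Q\, U|_2^2 \le {\rm e}^{2\omega \Delta t}\, |P\, U|_2^2 +2\, \langle W,W-Q\, W \rangle
-2\, \langle W,Q\, P\, U \rangle \\
+C\, h\, [w]^2 +C\, [w]\, |G|_2 +C\, |G|_2^2 \, .
\end{multline*}
The second equation in \eqref{closure0} shows that $\langle W,Q\, P\, U \rangle =\sum_y w_y^* M_y \, w_y$. By Lemma
\ref{lemflux}, the two scalar products above add up to at most $-2\, c_0 \, [w]^2$. For small $h$, Young's inequality
yields
\begin{equation*}
|P\, Q\, U|_2^2 +c_0 \, [w]^2 \le {\rm e}^{2\omega \Delta t}\, |P\, U|_2^2 +C\, |G|_2^2 \, .
\end{equation*}
Finally $\sum_{\Gamma_h} |U|^2 \le C\, [w]^2+2\, |G|_2^2$. Multiplying by $h^d$ gives \eqref{energy}.
\end{proof}

\subsubsection{The stability estimate}

Let $(U^n)$ solve \eqref{scheme} with this closure. Set $G^0:=f^0-\cB_0 \, f^0$ on $\Gamma_h$, so that $\Delta t \,
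|G^0|_\Gamma^2 \le C\, \| f^0 \|^2$. Lemma \ref{lemenergy} then applies to $U^n$ for all $n \ge 0$. Let
\begin{equation*}
a_n :={\rm e}^{-\gamma t_n}\, \| P\, U^n \| \, ,\qquad
b_n :={\rm e}^{-\gamma t_n-\omega \Delta t}\, \| P\, Q\, U^n \| \, ,\qquad
\theta :={\rm e}^{-(\gamma-\omega)\Delta t} \, .
\end{equation*}
The inequality \eqref{energy} becomes
\begin{equation}
\label{step1}
b_n^2 +c\, \Delta t \, {\rm e}^{-2\gamma t_n}\, |U^n|_\Gamma^2 \le a_n^2
+C\, \Delta t \, {\rm e}^{-2\gamma t_n}\, |G^n|_\Gamma^2 \, .
\end{equation}
The interior equation gives $a_{n+1} \le \theta \, b_n+\Delta t \, {\rm e}^{-\gamma t_{n+1}} \| F^n \|$. By convexity,
\begin{equation*}
a_{n+1}^2 \le \theta \, b_n^2 +\dfrac{\Delta t^2}{1-\theta} \, {\rm e}^{-2\gamma t_{n+1}}\, \| F^n \|^2 \, .
\end{equation*}
We multiply by $2-\theta$, and use $\theta \, (2-\theta) \le 1$ and $1-\theta \ge \gamma_* \, \Delta t$. This gives
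\begin{equation}
\label{step2}
(1+\gamma_* \, \Delta t)\, a_{n+1}^2 \le b_n^2 +\dfrac{2\, \Delta t}{\gamma_*} \, {\rm e}^{-2\gamma t_{n+1}}\,
\| F^n \|^2 \, .
\end{equation}
Summing \eqref{step1} and \eqref{step2} over $n$ proves \eqref{stab} with $\| P\, U^n \|$ in place of $\| U^n \|$. Since
$\| U^n \|^2=\| P\, U^n \|^2+h\, |U^n|_\Gamma^2$ and $\gamma_* \, \Delta t \le 1$, the missing terms are bounded by the
trace term. Proposition \ref{prop1} is proved.

\subsection{Proof of Proposition \ref{prop2}}

In this paragraph $\cB_\sigma,\cE_\sigma,s$ and $\Lambda$ refer to the given closure, and $q$ is fixed. We introduce a
large integer $R$ and assume $h \le R^{-2}$. Until $R$ is fixed, constants do not depend on it.

\subsubsection{Recovering a polynomial solution from ghost values}

Let $x \in \Gamma_h$, and let $\bar x$ be its projection on $\partial \Omega$. Let ${\mathcal P}_x$ be the space of
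$\R^N$-valued polynomials $\pi$ in time and space, defined near $(0,\bar x)$, of degree at most $q-1$, and such that
$L\, \pi$ and its derivatives up to order $q-2$ vanish at $(0,\bar x)$. We let $\| \pi \|_R$ be the sum of the norms of
the coefficients of the rescaled polynomial
\begin{equation*}
\widehat \pi(\tau,\xi) :=\pi(R\, h\, \tau,\bar x+R\, h\, \xi) \, .
\end{equation*}
We observe $\pi$ through the given closure, on the {\it window}
\begin{equation*}
{\mathcal W}_x :=\{ 0,\dots,R \} \times \{ x' \in \Gamma_h \, ,\ |x'-\bar x| \le R\, h \} \, .
\end{equation*}
For $R \ge r$ it contains $(0,x)$, and by \eqref{count} it has at most $C\, R^d$ elements.

Let $(\sigma,x') \in {\mathcal W}_x$. The vectors $\Lambda^{-\sigma}[\pi](x')$ and $(\cJ \pi)^{-\sigma}(x')$ involve
only values of $\pi$ within distance $C\, h$ of $(t_{-\sigma},x')$. On that set the oscillation of $\pi$ is at most
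$C\, \| \pi \|_R/R$. Both operations have bounded coefficients and map a constant $w$ to $E\, w$. Therefore
\begin{equation}
\label{nearconst}
\big| \Lambda^{-\sigma}[\pi](x')-E\, \pi(t_{-\sigma},x') \big|
+\big| (\cJ \pi)^{-\sigma}(x')-E\, \pi(t_{-\sigma},x') \big| \le \dfrac{C}{R} \, \| \pi \|_R \, .
\end{equation}

The window only sees a thin neighborhood of the boundary. The next Lemma shows that this is enough to determine $\pi$.
It is the only place where Assumption \ref{ass1} is used.

\begin{lemma}
\label{lemfit}
There are $R_0$ and $C$ such that for $R \ge R_0$, $h \le R^{-2}$, $x \in \Gamma_h$ and $\pi \in {\mathcal P}_x$,
\begin{equation}
\label{fit}
\| \pi \|_R^2 \le \dfrac{C}{R^d} \sum_{(\sigma,x') \in {\mathcal W}_x} \big| \Lambda^{-\sigma}[\pi](x') \big|^2 \, .
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are sequences $R_k \to \infty$, $h_k \le R_k^{-2}$, $x_k$ and $\pi_k$, with $\| \pi_k \|_{R_k}=1$, along
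which the right-hand side of \eqref{fit} (without the constant $C$) tends to $0$. By \eqref{nearconst} and the
injectivity of $E$,
\begin{equation}
\label{vanish}
R_k^{-d} \sum_{(\sigma,x') \in {\mathcal W}_{x_k}} |\pi_k(t_{-\sigma},x')|^2 \longrightarrow 0 \, .
\end{equation}
After extraction, $\bar x_k \to y \in \partial \Omega$ and $\widehat \pi_k \to \widehat \pi \neq 0$.

Since $R_k \, h_k \to 0$, the conditions defining ${\mathcal P}_{x_k}$ pass to the limit. They show that the Taylor
coefficients of $\partial_\tau \widehat \pi+\sum_i A_i(y)\, \partial_i \widehat \pi$ vanish at the origin up to order
$q-2$. This polynomial has degree at most $q-2$, so
\begin{equation}
\label{frozen}
\partial_\tau \widehat \pi +\sum_{i=1}^d A_i(y)\, \partial_i \widehat \pi =0 \, .
\end{equation}

Let $-\lambda<\tau_0<0$, $|\xi_0|<1$ and $\xi_0 \cdot \nu(y)=0$. In the rescaled variables, the boundary converges to the
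hyperplane $\xi \cdot \nu(y)=0$. Every boundary point is within $r\, h_k$ of a ghost point. Hence any fixed neighborhood
of $(\tau_0,\xi_0)$ contains, for large $k$, at least $c\, R_k^d$ rescaled points of the window: there are $c\, R_k$
time levels and $c\, R_k^{d-1}$ ghost points. By \eqref{vanish}, $\widehat \pi(\tau_0,\xi_0)=0$.

The polynomial $\widehat \pi$ thus vanishes on the whole hyperplane. Write $\widehat \pi=(\xi \cdot \nu(y))^j \, \pi_1$,
where $j \ge 1$ and $\pi_1$ does not vanish identically on the hyperplane. Dividing \eqref{frozen} by $(\xi \cdot
\nu(y))^{j-1}$, we find $j\, A_\nu(y)\, \pi_1=0$ on the hyperplane. This contradicts Assumption \ref{ass1}.
\end{proof}

\subsubsection{The corrected closure}

Let $V=(V^n)$ be a sequence of functions on $\Gamma_h$. For given $n$ and $x \in \Gamma_h$, let $\pi \in {\mathcal P}_x$
minimize
\begin{equation*}
\sum_{(\sigma,x') \in {\mathcal W}_x} \big| V^{n-\sigma}(x')-\Lambda^{-\sigma}[\pi](x') \big|^2 \, .
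\end{equation*}
By Lemma \ref{lemfit}, $\pi$ is unique and depends linearly on $V$. We define the correction
\begin{equation*}
(\cK V)^n(x) :=(\cJ \pi)^0(x)-\Lambda^0[\pi](x) \, ,
\end{equation*}
which is the defect of the given closure on the fitted polynomial. It depends only on $V^{n-R},\dots,V^n$.

A least squares fit is an orthogonal projection, so $\sum_{{\mathcal W}_x} |\Lambda^{-\sigma}[\pi](x')|^2 \le
\sum_{{\mathcal W}_x} |V^{n-\sigma}(x')|^2$. Together with \eqref{nearconst} and \eqref{fit}, this gives
\begin{equation*}
|(\cK V)^n(x)|^2 \le \dfrac{C}{R^2} \, \| \pi \|_R^2 \le \dfrac{C}{R^{d+2}} \sum_{(\sigma,x') \in {\mathcal W}_x}
|V^{n-\sigma}(x')|^2 \, .
\end{equation*}
By \eqref{count}, each ghost point $x'$ occurs in the windows of at most $C\, R^{d-1}$ points $x$. Hence
\begin{equation}
\label{smallK}
|(\cK V)^n|_\Gamma^2 \le \dfrac{C}{R^3} \sum_{\sigma=0}^R |V^{n-\sigma}|_\Gamma^2 \, .
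\end{equation}

The new closure consists in applying $I+\cK$ to the ghost values produced by the given one. In other words, $\Lambda$ is
replaced by $\widetilde \Lambda:=(I+\cK)\, \Lambda$. For fixed $R$ this is a closure in the sense of Definition
\ref{defclosure}, with $\widetilde s:=s+R$ in place of $s$.

It has order $q$. By invariance under translation in time, we may take $n=0$. Let $v$ be as in Definition
\ref{deforder}, let $x \in \Gamma_h$, and let $\pi$ be the Taylor polynomial of $v$ of degree $q-1$ at $(0,\bar x)$. Then
$\pi \in {\mathcal P}_x$. For $V=\Lambda[\pi]$ the minimizer is $\pi$ itself, so
\begin{equation*}
\widetilde \Lambda^0[\pi](x) =\Lambda^0[\pi](x)+(\cJ \pi)^0(x)-\Lambda^0[\pi](x) =(\cJ \pi)^0(x) \, .
\end{equation*}
On the stencil of the new closure, $v-\pi=O(h^q)\, \| v \|_{C^q}$. Thus $\widetilde \Lambda^0[v](x)-(\cJ v)^0(x)=O(h^q)\,
\| v \|_{C^q}$, with a constant that depends on $R$ but not on $h$.

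\subsubsection{Conclusion}

It remains to choose $R$ so that stability is preserved. Let $(U^n)$ solve \eqref{scheme} with the new closure and data
$f^0,\dots,f^{\widetilde s},F,G$. Set $V^n:=\sum_{\sigma=0}^s \cB_\sigma \, U^{n-\sigma}$ for $n \ge s$. Then
\begin{equation}
\label{newbc}
U^n =V^n+(\cK V)^n+G^n \quad \text{on } \Gamma_h \, ,\qquad n \ge \widetilde s+1 \, .
\end{equation}
Fix $\gamma>\omega$ and $n_*>\widetilde s$. Let ${\mathcal L}$ be the left-hand side of \eqref{stab}, and let
${\mathcal D}$ be the quantity in braces on the right, with $\widetilde s$ in place of $s$. Let also
\begin{equation*}
{\mathcal N}(Z) :=\sum_{n=\widetilde s+1}^{n_*} \Delta t \, {\rm e}^{-2\gamma t_n}\, |Z^n|_\Gamma^2 \, .
\end{equation*}

By \eqref{newbc}, the shifted sequence $(U^{n+R})_{n \ge 0}$ solves \eqref{scheme} for the {\it given} closure, with the
boundary source $G+\cK V$. We apply \eqref{stab} to it and multiply by ${\rm e}^{-2\gamma t_R} \le 1$. The terms of
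${\mathcal L}$ with $n<R$ are bounded by $C \sum_n \| f^n \|^2$. We obtain
\begin{equation}
\label{gain1}
{\mathcal L} \le C\, \big( {\mathcal D}+{\mathcal N}(\cK V) \big) \, .
\end{equation}
Next we sum \eqref{smallK}, using ${\rm e}^{-2\gamma t_n} \le {\rm e}^{-2\gamma t_{n-\sigma}}$. The levels $s<n \le
\widetilde s$ of $V$ involve only the initial data, and $\sum_{n=s+1}^{\widetilde s} \Delta t \, |V^n|_\Gamma^2 \le C\,
{\mathcal D}$. For the other levels we express $V$ by means of \eqref{newbc}. This gives
\begin{equation}
\label{gain2}
{\mathcal N}(\cK V) \le \dfrac{C}{R^2} \, \big( {\mathcal N}(V)+{\mathcal D} \big)
\le \dfrac{C}{R^2} \, \big( {\mathcal L}+{\mathcal D}+{\mathcal N}(\cK V) \big) \, .
\end{equation}
The constants in \eqref{gain1} and \eqref{gain2} do not depend on $R,h,\gamma,n_*$, and all the sums are finite. For $R$
large enough, the two inequalities imply ${\mathcal L} \le C\, {\mathcal D}$. This proves Proposition \ref{prop2}, and
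hence Theorem \ref{thm1}.

\section{Proof of Corollaries \ref{coro1} and \ref{coro2}. Convergence, and schemes with several time levels}
\label{section4}

\subsection{Proof of Corollary \ref{coro1}}

For $t_n \le T$, the error $U^n-(\cJ u)^n$ solves \eqref{scheme} with initial data of norm $O(h^p)$ and with the sources
\begin{equation*}
F^n =\dfrac{Q\, (\cJ u)^n-(\cJ u)^{n+1}}{\Delta t} \, ,\qquad G^n =\Lambda^n[u]-(\cJ u)^n \, .
\end{equation*}
By continuity, $L\, u$ and its derivatives vanish on $[0,T] \times \overline{\Omega}$. Definition \ref{deforder} shows
that both sources are $O(h^p)$ pointwise. Since $\Gamma_h$ has $O(h^{1-d})$ points, $\| F^n \|+|G^n|_\Gamma=O(h^p)$. It
remains to apply \eqref{stab} with $\gamma=\omega+1$.

\subsection{A local change of unknown}

The obvious change of unknown $H^{1/2}$ makes the scheme contractive, but it is not local. A polynomial approximation of
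$H^{1/2}$ is local, but its inverse is not. Whitehead's lemma on elementary matrices removes both defects.

\begin{lemma}
\label{lemS}
Assume \eqref{symmetrizer}. There is a matrix $S(\xi)$ such that $S$ and $S^{-1}$ are trigonometric polynomials with real
coefficients, $|S\, {\mathcal A}\, S^{-1}| \le 1$ for all $\xi$, and $E^* S(0)^* S(0)\, E=I$.
\end{lemma}

\begin{proof}
Since ${\mathcal A}(-\xi)=\overline{{\mathcal A}(\xi)}$ and $E$ is real, we may average $H(\xi)$ with
$\overline{H(-\xi)}$ and assume $H(-\xi)=\overline{H(\xi)}$. The functions constructed below inherit this symmetry. The
inequality in \eqref{symmetrizer} is unchanged when $H$ is multiplied by a positive scalar function. We may therefore
also assume $\det H(\xi)=\det H(0)$.

Let $H=T^*T$ be the Cholesky factorization, so that $|T\, {\mathcal A}\, T^{-1}|^2 \le 1-c\, |\xi|^{2m}$. The matrix
$T(0)^{-1}\, T(\xi)$ is smooth and triangular, with positive diagonal and determinant $1$. It is the product of a
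unipotent triangular matrix and of diagonal matrices whose only nontrivial block is $\text{\rm diag}(b,1/b)$, with $b$
smooth and positive. Because
\begin{equation*}
\begin{pmatrix} b & 0 \\ 0 & 1/b \end{pmatrix}
=\begin{pmatrix} 1 & 0 \\ 1/b-1 & 1 \end{pmatrix}
\begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}
\begin{pmatrix} 1 & 0 \\ b-1 & 1 \end{pmatrix}
\begin{pmatrix} 1 & -1/b \\ 0 & 1 \end{pmatrix} \, ,
\end{equation*}
we can write $T$ as a finite product
\begin{equation*}
T(\xi) =T(0) \prod_k \big( I+a_k(\xi)\, e_{i_k}\, e_{j_k}^* \big) \, ,\qquad i_k \neq j_k \, ,
\end{equation*}
where the $a_k$ are smooth and periodic and $(e_i)$ is the canonical basis.

Let $\eps>0$. Approximate $a_k$ in $C^{2m}$ by a trigonometric polynomial. Then correct the Taylor coefficients at $0$, up
to order $2\, m-1$, by adding a small trigonometric polynomial. After symmetrization, this gives a trigonometric
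polynomial $\widetilde a_k$ with real coefficients such that $|a_k-\widetilde a_k| \le \eps \, |\xi|^{2m}$ on
$[-\pi,\pi]^d$. Define $S$ by replacing each $a_k$ with $\widetilde a_k$ in the product. The inverse of $I+\widetilde a_k
\, e_{i_k} e_{j_k}^*$ is $I-\widetilde a_k \, e_{i_k} e_{j_k}^*$, so $S^{-1}$ is a trigonometric polynomial. Moreover
$|S-T| \le C\, \eps \, |\xi|^{2m}$. Hence $S(0)=T(0)$ and, for small $\eps$,
\begin{equation*}
|S\, {\mathcal A}\, S^{-1}| \le \big( 1+C\, \eps \, |\xi|^{2m} \big)^2 \, \big( 1-c\, |\xi|^{2m} \big)^{1/2} \le 1 \, .
\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of Corollary \ref{coro2}}

Let $S$ also denote the difference operator with symbol $S(\xi)$. Set $\widetilde Q:=S\, Q\, S^{-1}$, $\widetilde \cJ:=S\,
\cJ$ and $\widetilde E:=S(0)\, E$, and let $\widetilde C_\ell$ be the coefficients of $\widetilde Q$. We increase $r$ so
that it bounds the stencils of $\widetilde Q$, $\widetilde \cJ$ and $S^{-1}$. By Lemma \ref{lemS}, $\widetilde Q$ is a
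contraction and $\widetilde E^* \widetilde E=I$.

For constant coefficients, having order $p$ means that the relation $(\cJ v)^{n+1}=Q\, (\cJ v)^n$ holds exactly for all
polynomial solutions $v$ of degree at most $p$. This property passes to $\widetilde Q$ and $\widetilde \cJ$. Let
$\widetilde C:=\sum_\ell \widetilde C_\ell$. Constant solutions give $\widetilde C\, \widetilde E=\widetilde E$. A
contraction and its adjoint have the same fixed vectors, so $\widetilde E^* \widetilde C=\widetilde E^*$ as well. For the
solution $v=x_i \, w-t\, A_i \, w$, we have $\widetilde \cJ v=\widetilde E\, v+h\, z$ with a constant vector $z$.
Exactness reads
\begin{equation*}
-\lambda \, \widetilde E\, A_i \, w+z =\sum_\ell \ell_i \, \widetilde C_\ell \, \widetilde E\, w+\widetilde C\, z \, .
\end{equation*}
Multiplying by $\widetilde E^*$ gives the second relation in \eqref{consistency}. Thus Assumption \ref{ass3} holds with
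$\omega=0$, and Theorem \ref{thm1} and Corollary \ref{coro1} apply to $\widetilde Q$.

Let $\widetilde U^n$ be the resulting approximation. Then $U^n:=S^{-1}\, \widetilde U^n$ is defined on $\Omega_h$, and
$\| P\, (U^n-(\cJ u)^n) \| \le C\, \| \widetilde U^n-(\widetilde \cJ u)^n \|=O(h^p)$. At interior points whose distance to
$\partial \Omega$ exceeds $r\, h$, we have $U^{n+1}=S^{-1}\, \widetilde Q\, \widetilde U^n=Q\, U^n$. This completes the
proof.

\appendix
\section{On the noncharacteristic condition}
\label{appA}

At a characteristic boundary one does not expect the trace term in \eqref{stab} to be controlled. One might still hope for
closures of arbitrary order that satisfy the semigroup estimate alone. The simplest example shows that they need not exist.

\begin{proposition}
\label{propA}
Let $d=N=N'=1$, $\Omega=\, ]0,1/2[$, $L=\partial_t$, $B=0$ and $(\cJ v)^n=v(t_n)$. With $U_j:=U(j\, h)$, let
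\begin{equation*}
(Q\, U)_j :=U_j+\mu \, (U_{j+1}-2\, U_j+U_{j-1}) \, ,\qquad 0<\mu \le 1/2 \, .
\end{equation*}
Then Assumption \ref{ass3} holds with $\omega=0$. However, there is no closure of order $2$ for which the solutions of
\eqref{scheme} with $F=G=0$ satisfy, uniformly in $h$,
\begin{equation}
\label{semigroup}
\max_{0 \le t_n \le 1} \| U^n \|^2 \le C \sum_{n=0}^s \| f^n \|^2 \, .
\end{equation}
\end{proposition}

\begin{proof}
Assumption \ref{ass3} is clear. Suppose that such a closure exists. At the ghost point $0$ it reads
\begin{equation*}
U_0^n =\sum_{\sigma=0}^s \sum_{1 \le j \le \rho} b_{\sigma,j}(h)\, U_j^{n-\sigma} \, .
\end{equation*}
Along a sequence $h \to 0$, the coefficients converge to numbers $b_{\sigma,j}$. Testing the order of the closure on
functions equal to $1$ and to $x$ near the origin gives
\begin{equation}
\label{moments}
\sum_{\sigma,j} b_{\sigma,j}=1 \, ,\qquad \sum_{\sigma,j} j\, b_{\sigma,j}=0 \, .
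\end{equation}
Take initial data that vanish except for $f_1^s=1$ and $f_0^s=b_{0,1}(h)$, and renumber the level $s$ as $0$. For fixed $n$
and small $h$, the solution has not reached the other endpoint. Passing to the limit in \eqref{semigroup}, we find that the
solution of the limit scheme on the half-line $j \ge 0$ is bounded in $\ell^2$, uniformly in $n$.

For real $z>1$, the sum $\widehat U:=\sum_{n \ge 0} z^{-n}\, U^n$ therefore satisfies $|\widehat U|_2 \le C\, z/(z-1)$. Let
$\zeta \in \, ]0,1[$ be the root of $\mu \, (1-\zeta)^2=(z-1)\, \zeta$. The interior equations for $j \ge 2$ give
$\widehat U_j=a\, \zeta^j$ for $j \ge 1$. The equation for $j=1$ gives $\mu \, (a-\widehat U_0)=z$. Using the closure to
express $\widehat U_0$, we get
\begin{equation*}
\mu \, a\, \Big( 1-\sum_{\sigma,j} b_{\sigma,j}\, z^{-\sigma}\, \zeta^j \Big) =z \, .
\end{equation*}
As $z \to 1$, \eqref{moments} shows that the factor in parentheses is $O(z-1)+O((1-\zeta)^2)=O(z-1)$. Hence $|a| \ge
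c/(z-1)$, and
\begin{equation*}
|\widehat U|_2^2 \ge \dfrac{a^2\, \zeta^2}{1-\zeta^2} \ge \dfrac{c}{(z-1)^{5/2}} \, .
\end{equation*}
This contradicts the upper bound on $|\widehat U|_2$.
\end{proof}

\end{document}
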